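\documentclass[oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\II}{\mathbb{I}}
\newcommand{\Nc}{\mathsf{N}}
\newcommand{\Neq}{\mathsf{N}^{\mathrm{eq}}}
\newcommand{\Cone}{\mathsf{C}_1}
\newcommand{\Pfix}{\Psi_{\mathrm{fix}}}
\newcommand{\Pfree}{\Psi_{\mathrm{free}}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cG}{\mathcal{G}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\Var}{Var}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}

\begin{document}
\title{A Dichotomy for Nondeterministic Lifting Gadgets}
\author{Claude}
\date{Autonomous unpublished manuscript}

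\begin{abstract}
We study which fixed two-party gadgets $g$ lift the certificate complexity of every partial function $f$ to the nondeterministic communication complexity of $f\circ g^n$, up to a constant factor. Call $g$ \emph{light} if its rows and columns carry distributions $p,q$ such that $p(S)+q(T)<1$ for every nonempty monochromatic rectangle $S\times T$ in their support. Equivalently, $g$ contains one of two explicit $3\times4$ matrices or a transpose of one.

We show that every light gadget lifts, even if the protocol may use an equality test, and that for every other gadget such protocols can be exponentially cheaper than certificates. This classifies all finite gadgets in the model with equality. Without equality, we show that lightness is again necessary, outside a boundary case that needs at least six rows and six columns.

Two consequences for ordinary nondeterministic protocols are: (i) the smallest lifting gadgets have size $3\times4$; (ii) the index gadget lifts if and only if it has at least three addresses, and inner product lifts if and only if it has at least three bits.
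\end{abstract}

\maketitle

\section{Introduction}

A \emph{gadget} is a function $g:X\times Y\to\{0,1\}$ on finite sets, which we view as a matrix. Given a partial Boolean function $f$ on $n$ bits, consider the communication problem
\[
(f\circ g^n)(x,y):=f\bigl(g(x_1,y_1),\dots,g(x_n,y_n)\bigr),
\]
where Alice holds $x\in X^n$ and Bob holds $y\in Y^n$. The \emph{certificate complexity} $\Cone(f)$ is the least $d$ such that each $z\in f^{-1}(1)$ has a set of at most $d$ coordinates on which it agrees with no input in $f^{-1}(0)$.

The \emph{nondeterministic communication complexity} $\Nc(F)$ is the logarithm of the least number of rectangles that cover $F^{-1}(1)$ and avoid $F^{-1}(0)$. If we allow \emph{blocky} sets $\{(x,y):a(x)=b(y)\}$ in place of rectangles, for arbitrary maps $a,b$, we obtain the measure $\Neq(F)\le\Nc(F)$. It corresponds to verifying the witness with an equality test~\cite{PSS}. We say that $g$ \emph{lifts} if
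\[
\Nc(f\circ g^n)=\Omega(\Cone(f))\qquad\text{for all $n$ and all partial $f$}.
\]
Here and below, hidden constants depend only on $g$.

Our goal is to decide which gadgets lift. Let $p,q$ be distributions on $X,Y$. For nonempty $S\subseteq\supp p$ and $T\subseteq\supp q$, call the rectangle $S\times T$ \emph{heavy} if $g$ is constant on it and
\[
p(S)+q(T)\ge1.
\]
The gadget is \emph{light} if some choice of $p,q$ has no heavy rectangle. We prove the following dichotomy.

\begin{thm}\label{thm:main}
Let $g$ be any gadget.
\begin{enumerate}
\item If $g$ is light, then every partial function $f$ satisfies
\[
\Nc(f\circ g^n)\ge\Neq(f\circ g^n)=\Omega(\Cone(f)).
\]
\item If $g$ is not light, then for every large $d$ there is a partial function $f$ on $n\le d^{O(1)}$ bits with
\[
\Cone(f)\ge d\qquad\text{and}\qquad\Neq(f\circ g^n)\le(\log d)^{O(1)}.
\]
\end{enumerate}
\end{thm}

Lightness is a very mild condition. With a decomposition theorem of Fouquet, Giakoumakis and Vanherpe~\cite{FGV}, it can be read off from small submatrices.

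\begin{thm}\label{thm:forbidden}
A gadget is light if and only if, up to permuting rows, permuting columns and transposing, it contains one of
\[
M_1=\begin{pmatrix}1&1&0&0\\0&1&1&0\\0&0&1&1\end{pmatrix},\qquad
M_2=\begin{pmatrix}1&1&1&0\\0&1&0&0\\0&0&1&1\end{pmatrix}.
\]
\end{thm}

In particular, every gadget of VC dimension at least three lifts. Next, we show that the equality test is often unnecessary for the negative result.

\begin{thm}\label{thm:plain}
A gadget $g$ does not lift in either of the following cases.
\begin{enumerate}
\item For all $p,q$ there is a heavy rectangle with $p(S)+q(T)>1$.
\item The gadget is not light, and has at most five rows or at most five columns.
\end{enumerate}
\end{thm}

Thus, for protocols without equality, one case is not classified here. It consists of the non-light gadgets with at least six rows and six columns for which some $p,q$ give $p(S)+q(T)=1$ on all heavy rectangles. For the standard gadgets we obtain the exact answer.

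\begin{cor}\label{cor:standard}
\leavevmode
\begin{enumerate}
\item There is a lifting gadget with $k$ rows and $l\ge k$ columns if and only if $k\ge3$ and $l\ge4$.
\item The index gadget on $[m]\times\{0,1\}^m$ lifts if and only if $m\ge3$.
\item Inner product and disjointness on $\ell$-bit strings lift if and only if $\ell\ge3$.
\item Equality and greater-than do not lift, at any fixed size.
\end{enumerate}
\end{cor}

\subsection*{Context and related works}

Lifting theorems go back to Raz and McKenzie~\cite{RM}. The nondeterministic lifting theorem is due to G\"o\"os, Lovett, Meka, Watson and Zuckerman~\cite{GLMWZ}. It uses inner product on $\Theta(\log n)$ bits, and they asked whether a gadget of constant size suffices. Chattopadhyay, Filmus, Koroth, Meir and Pitassi~\cite{CFKMP} proved deterministic and randomized lifting for all gadgets of logarithmic length and exponentially small discrepancy. They asked how general the gadget can be. Theorem~\ref{thm:main} answers the first question for nondeterministic protocols, and settles the analogue of the second for fixed gadgets and nondeterministic protocols with equality.

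A systematic study of which gadgets admit lifting was undertaken by Alekseev, Filmus and Smal~\cite{AFS}. They prove dichotomies in several settings, and the one that concerns two-party protocols starts from block sensitivity. Block sensitivity was known to lift with small gadgets by work of Zhang~\cite{Zhang} and of G\"o\"os and Pitassi~\cite{GP}. For partial functions, however, it can be constant while the certificate complexity is linear.

Closest to our positive result is the recent work of Pabbaraju~\cite{Pab}. He lifts the certificate complexity of one specific family of DNFs with an $8\times8$ cyclic gadget, by a spectral argument tailored to that family. His gadget is light, as is the $4\times4$ versatile gadget of~\cite{GP}, so both work for every outer function. On the negative side, Beame and Koroth~\cite{BK} showed that for small gadgets with a constant row or column, the image of a rectangle that is dense under the uniform measure need not contain a large subcube. Our distributions $p,q$ give such rows and columns no weight. One of our protocols uses counting rectangles similar to theirs.

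\subsection*{Our approach}

For a light gadget, the $0$-entries and the $1$-entries carry distributions $\mu_0,\mu_1$ with the same marginals and connected supports. Fix $z\in f^{-1}(1)$ and a rectangle of large measure under $\mu_{z_1}\otimes\dots\otimes\mu_{z_n}$. We want a small set $Q$ of coordinates such that, within the rectangle, the gadget outputs can be held at $z$ on $Q$ and set arbitrarily elsewhere.

We remove the coordinates one at a time, in the manner of Frankl and R\"odl~\cite{FR}. Our potential is the hypercontractive norm of the measure restricted to the rectangle. If the functions attaining this norm depend noticeably on the next coordinate, we put it in $Q$, and the potential grows by a constant factor.

Otherwise we make the coordinate free, and we must do so with no loss at all, since this may happen $n$ times. We draw a random threshold, and require Alice's options at this coordinate to have weight above it and Bob's to have weight above a complementary threshold. This is a weighted two-sided form of the usual induction behind the Sauer--Shelah lemma~\cite{Sauer,Shelah}. Lightness leaves some slack, which yields a gain whenever exactly one player is constrained. There is a loss when both are. But because we work with extremal functions, two rare events, one on each side, seldom occur together. The gain therefore dominates, however small the slack is. This is why the gadget need not be large.

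For the converse, consider the empirical distribution of the players' input pairs. It has a heavy rectangle. If the input uses this rectangle, a count proves that many outputs equal~$1$. If not, the gadget splits into two smaller ones, both players know which one each coordinate uses, and we recurse.

\subsection*{Organization}

Section~\ref{sec:prelim} collects the basic properties of light gadgets. Section~\ref{sec:elim} defines and analyzes the elimination process. The results stated above are derived in Section~\ref{sec:main}. The protocols needed for the negative results are constructed last, in Section~\ref{sec:protocols}.

\section{Preliminaries}\label{sec:prelim}

\subsection*{General}

We write $[n]=\{1,\dots,n\}$, and $\II\{C\}$ for the indicator of a condition~$C$. Logarithms are to base~$2$. A \emph{$b$-rectangle} is a nonempty rectangle on which $g$ equals $b$. Let $G_b$ be the bipartite graph on $X\sqcup Y$ with edge set $g^{-1}(b)$. If $\mu$ is a distribution on $X\times Y$ with marginals $p,q$, and bars denote complements, then
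\begin{equation}\label{eq:ie}
\mu(S\times T)-\mu(\bar S\times\bar T)=p(S)+q(T)-1.
\end{equation}

A blocky set is a union of rectangles $A_i\times B_i$ in which the $A_i$ are pairwise disjoint and the $B_i$ are pairwise disjoint. Rectangles are blocky, and both classes are closed under intersection.

\subsection*{Light gadgets}

\begin{lem}\label{lem:couplings}
Let $p,q$ have full support. There is no heavy rectangle if and only if, for each $b\in\{0,1\}$, the graph $G_b$ is connected and there is a distribution $\mu_b$ with marginals $p,q$ and support exactly $g^{-1}(b)$.
\end{lem}

\begin{proof}
Suppose there is no heavy rectangle. Then no row or column is constant. Choose $\gamma>0$, smaller than every $p(x)$ and $q(y)$, such that
\begin{equation}\label{eq:slack}
p(S)+q(T)\le1-\gamma\qquad\text{for every nonempty monochromatic }S\times T.
\end{equation}
Spread a mass of $\gamma$ evenly over the edges of $G_b$. The remaining marginals $p',q'$ are nonnegative and have total mass $1-\gamma$ each. By the max-flow min-cut theorem, they can be coupled along $G_b$ provided that $p'(S)+q'(T)\le1-\gamma$ whenever $S\times T$ contains no edge of $G_b$. This is trivial if $S$ or $T$ is empty, and follows from~\eqref{eq:slack} otherwise. Hence $\mu_b$ exists.

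If $G_b$ were disconnected, with a component $S\sqcup T$, then $S\times\bar T$ and $\bar S\times T$ would be $(1-b)$-rectangles, since there are no isolated vertices. Their weights $p(S)+q(\bar T)$ and $p(\bar S)+q(T)$ add up to $2$, so one would be heavy.

Conversely, let $S\times T$ be a heavy $(1-b)$-rectangle. By~\eqref{eq:ie}, $\mu_b$ vanishes on both $S\times T$ and $\bar S\times\bar T$. Then no edge of $G_b$ joins $S\sqcup\bar T$ to $\bar S\sqcup T$, and $G_b$ is disconnected.
\end{proof}

Until the end of Section~\ref{sec:elim}, $g$ is a light gadget, restricted to the supports of $p$ and $q$. We fix $\gamma,\mu_0,\mu_1$ as above, and let $1/M$ be the least of the numbers $p(x),q(y)$. Expectations and norms of functions on $X^n$ and $Y^n$ refer to $p^{\otimes n}$ and $q^{\otimes n}$.

\subsection*{Two inequalities}

Distributions with connected support are hypercontractive, as shown by Ahlswede and G\'acs~\cite{AG}. We need a version with a remainder term, and include its short proof. For a nonzero function $\alpha\ge0$, put $\sigma(\alpha)^2:=\Var[\alpha]/(\EE\alpha)^2$.

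\begin{lem}\label{lem:hyper}
There are $r\in(1,2)$ and $c_0>0$ such that for $b\in\{0,1\}$ and all nonzero $\alpha:X\to[0,\infty)$ and $\beta:Y\to[0,\infty)$,
\[
\|\alpha\|_r\|\beta\|_r\ge\EE_{\mu_b}[\alpha(x)\beta(y)]\cdot\bigl(1+c_0\sigma(\alpha)^2+c_0\sigma(\beta)^2\bigr)^{1/2}.
\]
\end{lem}

\begin{proof}
Two functions of mean $0$ and variance $1$ have correlation $1$ under $\mu_b$ only if they agree along every edge of $G_b$. This is impossible, as $G_b$ is connected. By compactness, all such correlations are at most some $\rho\in(0,1)$.

Normalize $\EE\alpha=\EE\beta=1$, so that $\alpha,\beta\le M$, and write $s=\sigma(\alpha)$, $t=\sigma(\beta)$. By Taylor's theorem,
\[
\xi^r\ge1+r(\xi-1)+\kappa(\xi-1)^2\quad\text{for }0\le\xi\le M,\qquad\kappa:=\tfrac12r(r-1)M^{r-2}.
\]
Take $r$ close enough to $2$ that $\kappa>\rho$. Since $\|\alpha\|_r\ge1$, we have $\|\alpha\|_r^2\ge\|\alpha\|_r^r\ge1+\kappa s^2$, and likewise for $\beta$. Therefore
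\[
\|\alpha\|_r^2\|\beta\|_r^2\ge(1+\kappa s^2)(1+\kappa t^2)\ge(1+\rho st)^2+(\kappa-\rho)(s^2+t^2).
\]
As $\EE_{\mu_b}[\alpha\beta]\le\min\{1+\rho st,M\}$, we may take $c_0=(\kappa-\rho)/M^2$.
\end{proof}

We fix this $r$ and abbreviate $\|\cdot\|=\|\cdot\|_r$.

\begin{fact}[Clarkson~\cite{Clarkson}]\label{fact:clarkson}
Let $r'=r/(r-1)$. On any probability space,
\[
\Bigl\|\frac{F+H}{2}\Bigr\|^{r'}+\Bigl\|\frac{F-H}{2}\Bigr\|^{r'}\le\Bigl(\frac{\|F\|^r+\|H\|^r}{2}\Bigr)^{r'/r}.
\]
\end{fact}

\section{Elimination Process}\label{sec:elim}

For $z\in\{0,1\}^n$ let $\mu_z=\mu_{z_1}\otimes\dots\otimes\mu_{z_n}$. The \emph{potential} of a pair $A\subseteq X^n$, $B\subseteq Y^n$ is
\[
\Psi_z(A,B):=\max\ \EE_{\mu_z}[\varphi(x)\psi(y)],
\]
where $\varphi,\psi\ge0$ range over functions supported in $A,B$ with $\|\varphi\|,\|\psi\|\le1$. For $n=0$ the potential is $1$ if both sets are nonempty, and $0$ otherwise. This section proves that a rectangle of large potential maps onto a large subcube through~$z$.

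\begin{thm}\label{thm:subcube}
There is $c>0$ such that the following holds for all $n,z,A,B$. If $\Psi_z(A,B)>0$, then there is $Q\subseteq[n]$ with
\[
(1+c)^{|Q|}\le1/\Psi_z(A,B)
\]
such that every string that agrees with $z$ on $Q$ lies in $g^n(A\times B)$.
\end{thm}

Let $n\ge1$. We write the players' inputs as $(x,u)\in X\times X^{n-1}$ and $(y,v)\in Y\times Y^{n-1}$, and put $z'=(z_2,\dots,z_n)$ and $\Psi=\Psi_z(A,B)$. A pair $A'\subseteq X^{n-1}$, $B'\subseteq Y^{n-1}$ is \emph{$b$-safe} if for all $u\in A'$ and $v\in B'$ there are $x,y$ with
\[
(x,u)\in A,\qquad(y,v)\in B,\qquad g(x,y)=b.
\]
Let $\Pfix$ be the maximum of $\Psi_{z'}(A',B')$ over $z_1$-safe pairs, and let $\Pfree$ be its maximum over pairs that are both $0$-safe and $1$-safe.

\begin{lem}\label{lem:step}
There is $c>0$, depending only on $g$, such that whenever $\Psi>0$,
\[
\Pfix\ge(1+c)\Psi\qquad\text{or}\qquad\Pfree\ge\Psi.
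\]
\end{lem}

\begin{proof}[Proof of Theorem~\ref{thm:subcube}]
Use induction on $n$, the case $n=0$ being trivial. If $\Pfree\ge\Psi$, apply the induction hypothesis to a pair attaining $\Pfree$ and keep the same $Q$. Otherwise apply it to a pair attaining $\Pfix$ and add the first coordinate to $Q$. In both cases, safety extends any $(u,v)$ in the smaller rectangle to a point of $A\times B$ with the required first output.
\end{proof}

We turn to Lemma~\ref{lem:step}. Fix functions $\varphi,\psi$ attaining $\Psi$. They have norm~$1$. Write $\mu=\mu_{z_1}$, and $\langle F',H'\rangle=\EE_{\mu_{z'}}[F'(u)H'(v)]$. Define
\[
F(u):=\|\varphi(\cdot,u)\|,\qquad H(v):=\|\psi(\cdot,v)\|,
\]
so that $\|F\|=\|H\|=1$. Let $\eta>0$ be given by
\begin{equation}\label{eq:eta}
(1+\eta)^2=(1-\gamma)^{-(1-1/r)}.
\end{equation}
Call a function $\alpha\ge0$ on $X$ or $Y$ \emph{flat} if $\max\alpha\le(1+\eta)\min\alpha$. Let $I$ be the set of $u$ for which $\varphi(\cdot,u)$ is not flat, and $J$ the set of $v$ for which $\psi(\cdot,v)$ is not flat. We measure the dependence on the first coordinate by
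\[
\delta_I:=\EE[F^r\mathbf 1_I],\qquad\delta_J:=\EE[H^r\mathbf 1_J],\qquad\delta:=\max\{\delta_I,\delta_J\}.
\]
Lemma~\ref{lem:step} follows at once from Lemmas~\ref{lem:fix} and~\ref{lem:free} below.

\subsection{Fixing a coordinate}

\begin{lem}\label{lem:fix}
For every $\delta_0>0$ there is $c>0$, depending only on $g$ and $\delta_0$, such that $\Pfix<(1+c)\Psi$ implies $\delta\le\delta_0$.
\end{lem}

\begin{proof}
In this proof, $o(1)$ denotes a quantity that tends to $0$ as $c\to0$, at a rate depending only on $g$. By symmetry it is enough to show $\delta_J=o(1)$. Set
\[
\varphi_x:=\varphi(x,\cdot),\qquad\psi_y:=\psi(y,\cdot),\qquad\chi_x:=\sum_y\mu(y\mid x)\,\psi_y,
\]
and let $\alpha(x)=\|\varphi_x\|$ and $\beta(y)=\|\psi_y\|$. Then $\|\alpha\|=\|\beta\|=1$. For each $x$, the pair $(\supp\varphi_x,\supp\chi_x)$ is $z_1$-safe. Hence
\[
\Psi=\EE_{x\sim p}\langle\varphi_x,\chi_x\rangle\le\Pfix\cdot\EE_{x\sim p}\bigl[\alpha(x)\|\chi_x\|\bigr].
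\]
With the hypothesis and the triangle inequality, this gives
\begin{equation}\label{eq:near}
\frac1{1+c}\le\EE_{x\sim p}\bigl[\alpha(x)\|\chi_x\|\bigr]\le\EE_\mu[\alpha(x)\beta(y)].
\end{equation}
By Lemma~\ref{lem:hyper}, $\sigma(\alpha)$ and $\sigma(\beta)$ are $o(1)$. Since $p,q$ have full support, all values of $\alpha$ and $\beta$ are $1+o(1)$. Thus $\|\chi_x\|\le1+o(1)$ for all $x$, and then~\eqref{eq:near} forces $\|\chi_x\|\ge1-o(1)$ for all~$x$.

Let $y\ne y'$ be neighbors of the same $x$ in $G_{z_1}$, and let $\theta>0$ be the smaller of $\mu(y\mid x)$ and $\mu(y'\mid x)$. Then $\chi_x$ equals $\theta(\psi_y+\psi_{y'})$ plus a nonnegative combination of the functions $\psi_{y''}$ of total weight $1-2\theta$. It follows that $\|\psi_y+\psi_{y'}\|\ge2-o(1)$, and Fact~\ref{fact:clarkson} yields $\|\psi_y-\psi_{y'}\|=o(1)$. As $G_{z_1}$ is connected, the same estimate holds for all $y,y'\in Y$.

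Finally, for $v\in J$,
\[
H(v)\le\max_y\psi_y(v)\le\frac{1+\eta}{\eta}\sum_{y,y'}|\psi_y(v)-\psi_{y'}(v)|.
\]
Taking norms gives $\delta_J^{1/r}=\|H\mathbf 1_J\|=o(1)$.
\end{proof}

\subsection{Freeing a coordinate}

\begin{lem}\label{lem:free}
There is $\delta_0>0$, depending only on $g$, such that $\delta\le\delta_0$ implies $\Pfree\ge\Psi$.
\end{lem}

\begin{proof}
\emph{The random threshold.} Let $S_u=\supp\varphi(\cdot,u)$ and $T_v=\supp\psi(\cdot,v)$. Draw $t$ uniformly from $[0,1-\gamma]$ and put
\[
A_t:=\{u:p(S_u)>t\},\qquad B_t:=\{v:q(T_v)>1-\gamma-t\}.
\]
For $u\in A_t$ and $v\in B_t$, the rectangle $S_u\times T_v$ is nonempty, and by~\eqref{eq:slack} it contains both values of $g$. So $(A_t,B_t)$ is $0$-safe and $1$-safe. Define
\[
F_t(u):=\frac{F(u)\,\II\{u\in A_t\}}{\Pr[u\in A_t]^{1/r}},\qquad
H_t(v):=\frac{H(v)\,\II\{v\in B_t\}}{\Pr[v\in B_t]^{1/r}},
\]
where $0/0=0$. Then $\EE_t\|F_t\|^r=\EE_t\|H_t\|^r=1$. Moreover, $\|F_t\|$ is nonincreasing in $t$ and $\|H_t\|$ is nondecreasing. By Chebyshev's integral inequality, $\EE_t[\|F_t\|^r\|H_t\|^r]\le1$. Jensen's inequality now gives
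\begin{equation}\label{eq:upper}
\EE_t\langle F_t,H_t\rangle\le\Pfree\cdot\EE_t\bigl[\|F_t\|\|H_t\|\bigr]\le\Pfree.
\end{equation}

\emph{A pointwise comparison.} Let
\[
w(u,v):=\EE_\mu[\varphi(x,u)\psi(y,v)],\qquad m(u,v):=\EE_t[F_t(u)H_t(v)].
\]
We claim that for a constant $c_1>0$,
\begin{equation}\label{eq:pointwise}
m(u,v)\ge\begin{cases}
w(u,v)&\text{if }u\notin I\text{ and }v\notin J,\\
(1+c_1)\,w(u,v)&\text{if exactly one of }u\in I,\ v\in J\text{ holds.}
\end{cases}
\end{equation}
We may assume $F(u)H(v)>0$ and, by symmetry, $v\notin J$. Then $T_v=Y$, so $H_t(v)=H(v)$ for all $t$, and
\[
m(u,v)=F(u)H(v)\Pr[u\in A_t]^{1-1/r}.
\]

Suppose first that $S_u=X$, which is always so when $u\notin I$. Then $m(u,v)=F(u)H(v)\ge w(u,v)$ by Lemma~\ref{lem:hyper}. If in addition $u\in I$, the largest and smallest values of $\varphi(\cdot,u)$ differ by at least $\eta/(1+\eta)$ times its mean. Thus $\sigma(\varphi(\cdot,u))^2\ge\eta^2/(4M(1+\eta)^2)$, and Lemma~\ref{lem:hyper} gains a constant factor.

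Suppose next that $S_u\ne X$. Then $p(S_u)\le1-\gamma$, so $\Pr[u\in A_t]=p(S_u)/(1-\gamma)$. By flatness, $\psi(\cdot,v)\le(1+\eta)H(v)$. By H\"older's inequality, $\EE[\varphi(\cdot,u)]\le F(u)\,p(S_u)^{1-1/r}$. Using~\eqref{eq:eta},
\[
w(u,v)\le(1+\eta)F(u)H(v)\,p(S_u)^{1-1/r}=\frac{m(u,v)}{1+\eta}.
\]
This proves~\eqref{eq:pointwise}.

\emph{Using extremality.} Consider the probability distribution
\[
\pi(u,v):=\mu_{z'}(u,v)\,w(u,v)/\Psi.
\]
For $|s|<1$, the function $(1+s\mathbf 1_I(u))\varphi(x,u)$ is nonnegative and supported in $A$. Testing it against $\psi$ in the definition of $\Psi$ gives
\[
1+s\,\pi[u\in I]\le\bigl(1+((1+s)^r-1)\delta_I\bigr)^{1/r}.
\]
The two sides agree at $s=0$, so their derivatives agree there. That is, $\pi[u\in I]=\delta_I$. Likewise $\pi[v\in J]=\delta_J$. Testing $\varphi\mathbf 1_I$ against $\psi\mathbf 1_J$ gives
\[
\pi[u\in I,\ v\in J]\le(\delta_I\delta_J)^{1/r}\le\delta^{2/r}.
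\]
Hence exactly one of the two events occurs with probability at least $\delta-\delta^{2/r}$. Combining~\eqref{eq:upper}, \eqref{eq:pointwise} and $m\ge0$,
\[
\frac{\Pfree}{\Psi}\ge\frac{\EE_{\mu_{z'}}[m(u,v)]}{\Psi}\ge1-\delta^{2/r}+c_1\bigl(\delta-\delta^{2/r}\bigr).
\]
Since $2/r>1$, the right side is at least $1$ for all sufficiently small $\delta$.
\end{proof}

\section{Proofs of the Main Results}\label{sec:main}

We begin with the lifting theorem. The Cauchy--Schwarz step that handles blocky sets is familiar from lower bounds against equality oracles; see~\cite{CLV,GHR}.

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(i)}]
Restricting $g$ to the supports of $p,q$ does not increase $K:=\Neq(f\circ g^n)$. Let $z\in f^{-1}(1)$. The measure $\mu_z$ is supported on $1$-inputs of $f\circ g^n$, so some blocky set $\bigcup_iA_i\times B_i$ of an optimal cover has measure at least $2^{-K}$. Testing the potential on indicator functions,
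\[
2^{-K}\le\sum_i\mu_z(A_i\times B_i)\le\max_i\Psi_z(A_i,B_i)\cdot\sum_i\bigl(p^{\otimes n}(A_i)\,q^{\otimes n}(B_i)\bigr)^{1/r}.
\]
The last sum is at most $1$, by $1/r>1/2$ and the Cauchy--Schwarz inequality. Apply Theorem~\ref{thm:subcube} to the maximizing rectangle. We get a set $Q$ with $|Q|\le K/\log(1+c)$ such that every string agreeing with $z$ on $Q$ is in the image of this rectangle. No such string lies in $f^{-1}(0)$, so $\Cone(f)\le K/\log(1+c)$.
\end{proof}

\subsection*{Optimality of our result}

For a distribution $\mu$ on $X\times Y$, heaviness refers to the marginals of $\mu$. Consider the following condition on a gadget:
\begin{equation}\label{eq:star}
\begin{gathered}
\text{every distribution $\mu$ on $g^{-1}(1)$ has a heavy rectangle}\\
\text{that is a $0$-rectangle or has positive $\mu$-measure.}
\end{gathered}\tag{$*$}
\end{equation}
Both negative results come from the next proposition, which is proved in Section~\ref{sec:protocols}. Its first part is Theorem~\ref{thm:main}(ii).

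\begin{prop}\label{prop:negative}
In each of the following cases there are partial functions $f_d$, for all large $d$, on $n\le d^{O(1)}$ bits and with $\Cone(f_d)\ge d$, that satisfy the stated bound.
\begin{enumerate}
\item If $g$ is not light, then $\Neq(f_d\circ g^n)\le(\log d)^{O(1)}$.
\item If $g$ satisfies~\eqref{eq:star}, then $\Nc(f_d\circ g^n)=o(d)$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:plain}]
We verify~\eqref{eq:star}. In case (i) it follows from~\eqref{eq:ie}.

In case (ii), assume by symmetry that $g$ has at most five rows. Let $\mu$ be a distribution on $g^{-1}(1)$, and restrict $g$ to the supports of its marginals $p,q$. There is a heavy rectangle $S\times T$, and we are done unless it is a $1$-rectangle of measure zero. In that case~\eqref{eq:ie} shows that $p(S)+q(T)=1$ and that $\mu$ is supported on $(S\times\bar T)\cup(\bar S\times T)$. The sets $S$ and $\bar S$ are both nonempty, and one of them has at most two elements. Let $\Gamma(x)=\{y:\mu(x,y)>0\}$, so that $q(\Gamma(x))\ge p(x)$.

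If $|S|\le2$, pick $x\in S$ with $2p(x)\ge p(S)$. Then $\Gamma(x)\subseteq\bar T$, and $\{x\}\times(\Gamma(x)\cup T)$ is a $1$-rectangle of weight at least $2p(x)+q(T)\ge1$. If $|\bar S|\le2$, pick $x\in\bar S$ with $2p(x)\ge p(\bar S)$. Then $\Gamma(x)\subseteq T$, and $(S\cup\{x\})\times\Gamma(x)$ is a $1$-rectangle of weight at least $p(S)+2p(x)\ge1$. Both rectangles have positive measure.
\end{proof}

\subsection{Forbidden submatrices}

Let $P_7$ be the path on seven vertices, and let $S_{1,2,3}$ be the tree formed by three paths with $1$, $2$ and $3$ edges that share an endpoint. These are the graphs $G_1$ of $M_1$ and $M_2$. We use the following known result.

\begin{thm}[Fouquet, Giakoumakis and Vanherpe~\cite{FGV}]\label{thm:fgv}
Let $G$ be a bipartite graph with sides $X,Y$ and at least two vertices, with no induced $P_7$ and no induced $S_{1,2,3}$. Then its vertices can be partitioned into nonempty sets $V_1,V_2$ so that each of
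\[
(X\cap V_1)\times(Y\cap V_2),\qquad(X\cap V_2)\times(Y\cap V_1)
\]
consists only of edges or only of non-edges.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:forbidden}]
The matrices
\[
\begin{pmatrix}2&1&-2&-1\\-1&1&1&-1\\-1&-2&1&2\end{pmatrix},\qquad
\begin{pmatrix}2&1&1&-4\\-1&4&-2&-1\\-1&-5&1&5\end{pmatrix}
\]
have zero row and column sums, and are positive exactly on the $1$-entries of $M_1$ and $M_2$, respectively. After normalization, their positive and negative parts are distributions with equal marginals. For both matrices, $G_0$ and $G_1$ are connected. By Lemma~\ref{lem:couplings}, $M_1$ and $M_2$ are light, and so is every gadget containing one of them.

Conversely, let $g$ be light and restrict it to the supports of $p,q$. If it contains neither matrix, apply Theorem~\ref{thm:fgv} to $G_1$. If one of the sets $X\cap V_i$, $Y\cap V_i$ is empty, then $g$ has a constant row or column, which is a heavy rectangle. Otherwise we have two nonempty monochromatic rectangles whose weights add up to $2$, and one of them is heavy. Both cases contradict the choice of $p,q$.
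\end{proof}

\subsection{Standard gadgets}

\begin{proof}[Proof of Corollary~\ref{cor:standard}]
By Lemma~\ref{lem:couplings}, a light gadget has a $k'\times l'$ submatrix on which both $G_0$ and $G_1$ are connected. Counting edges gives $2(k'+l'-1)\le k'l'$, so this submatrix is at least $3\times4$ or $4\times3$. It uses no constant row or column of the gadget.

Hence gadgets with at most two rows and gadgets of size $3\times3$ are not light. Neither are inner product and disjointness for $\ell\le2$, which are at most $4\times4$ and have a constant row and a constant column. By Theorem~\ref{thm:plain}(ii), none of these lifts. On the other hand, the index gadget with $m\ge3$ contains $M_1$. So do inner product and disjointness for $\ell\ge3$, on the rows given by three unit vectors. These gadgets, and any other extension of $M_1$, lift by Theorems~\ref{thm:main} and~\ref{thm:forbidden}. This proves (i)--(iii).

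For (iv) we check~\eqref{eq:star}. Let $X',Y'$ be the supports of the marginals of $\mu$. For equality, either $\mu$ is a point mass, whose support is heavy, or $\{x\}\times(Y'\setminus\{x\})$ is a heavy $0$-rectangle for any $x\in X'$. For greater-than, $\{\max X'\}\times Y'$ is a heavy $1$-rectangle of positive measure.
\end{proof}

Lemma~\ref{lem:couplings} with uniform $p,q$ also shows that the gadgets $\II\{x+y\in\{2,3\}\}$ on $\mathbb Z_4$ from~\cite{GP} and $\II\{y-x\notin\{-1,0,1\}\}$ on $\mathbb Z_8$ from~\cite{Pab} are light.

\section{Protocols from Heavy Rectangles}\label{sec:protocols}

We prove the two parts of Proposition~\ref{prop:negative} together. In the \emph{equality model}, a \emph{test} is a blocky set, and a function $k(d)$ is \emph{small} if it is at most $(\log d)^{O(1)}$. In the \emph{plain model}, a test is a rectangle, and $k(d)$ is small if it is $o(d)$.

\subsection{A setup with set families}

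Let $\cZ$ be a family of nonempty subsets of $[n]$, and let $\tau(\cZ)$ be the least size of a set that meets all its members. Define a partial function $f_\cZ$ by $f_\cZ(1^n)=1$, and $f_\cZ(z)=0$ if $\{i:z_i=0\}\in\cZ$. Then $\Cone(f_\cZ)=\tau(\cZ)$.

For the induction we let the gadget vary with the coordinate. Given gadgets $g_1,\dots,g_n$, the \emph{zero set} of an input $(x,y)$ is $\{i:g_i(x_i,y_i)=0\}$. The input is \emph{positive} if its zero set is empty. A test \emph{excludes} $\cZ$ if none of its inputs has its zero set in $\cZ$. For a finite class $\cG$ of gadgets and families $\cZ_1,\dots,\cZ_L$ on $[n]$, let
\[
\cost_\cG(\cZ_1,\dots,\cZ_L)
\]
be the least integer $k\ge1$ such that for all $g_1,\dots,g_n\in\cG$, the positive inputs can be covered by at most $2^k$ tests, each of which excludes at least one of the families.

Call $\cG$ \emph{weak} if for all large $d$ there is a family $\cZ$ on $d^{O(1)}$ points with $\tau(\cZ)\ge d$ and $\cost_\cG(\cZ)$ small. Our goal is to show that $\{g\}$ is weak.

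\subsection{Excluding one of several families}

It suffices to exclude one out of boundedly many families, even if the input dictates which one. The proof uses an addressing construction in the style of cheat sheets~\cite{ABK}.

\begin{lem}\label{lem:choice}
Let $L$ be a constant. Suppose that for all large $d$ there are families $\cZ_1,\dots,\cZ_L$ on $n\le d^{O(1)}$ points such that $\tau(\cZ_e)\ge d$ for all $e$, and $k:=\cost_\cG(\cZ_1,\dots,\cZ_L)$ is small. Then $\cG$ is weak.
\end{lem}

\begin{proof}
Let $N=\lceil d/k\rceil$. By a random choice and a union bound, there are $s=O(\log2N)$ maps $h_1,\dots,h_s:[N]\to[L]$ such that every $L$-element subset of $[N]$ is mapped onto $[L]$ by one of them.

The new ground set consists of $s$ \emph{address blocks}, each a copy of $[n]$, and $N$ \emph{data blocks} of size $k$. A set has \emph{address} $j\in[N]$ if it meets the $j$th data block and, for every $i$, its trace on the $i$th address block belongs to $\cZ_{h_i(j)}$. Let $\cZ$ consist of all sets that have an address.

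A set $Q$ with $|Q|<d\le Nk$ omits a point of some data block $j$. In the $i$th address block it is disjoint from a member of $\cZ_{h_i(j)}$. So $Q$ is disjoint from a set with address $j$, and $\tau(\cZ)\ge d$.

Given a positive input, choose in the $i$th address block one of the $2^k$ tests that contains it, and say this test excludes $\cZ_{e_i}$. Together these tests rule out every address $j$, except those with $h_i(j)\ne e_i$ for all $i$. By the choice of the maps, at most $L-1$ addresses remain. Rule them out by specifying both players' inputs on the corresponding data blocks. Hence
\[
\cost_\cG(\cZ)\le sk+O(k)=O\bigl(k\log(4d/k)\bigr),
\]
which is small in either model.
\end{proof}

\begin{lem}\label{lem:union}
If $\cG_1$ and $\cG_2$ are weak, then so is $\cG_1\cup\cG_2$.
\end{lem}

\begin{proof}
Let $\cW_1$ on $[n_1]$ and $\cW_2$ on $[n_2]$ witness weakness for the parameter $d$. Take a grid with $n_2$ rows of length $n_1$. Let $\cZ_1$ consist of the sets whose trace on every row is in $\cW_1$, and let $\cZ_2=\{W\times[n_1]:W\in\cW_2\}$. Both families have $\tau\ge d$.

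Assign gadgets from $\cG_1\cup\cG_2$ to the cells. If some row uses only gadgets from $\cG_1$, then the tests for $\cW_1$ on that row exclude $\cZ_1$. Otherwise pick in every row a cell with a gadget from $\cG_2$. The tests for $\cW_2$ on these cells exclude $\cZ_2$. Now apply Lemma~\ref{lem:choice}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:negative}}

In the equality model we assume that $g$ is not light, and in the plain model we assume~\eqref{eq:star}. Both hypotheses pass to submatrices. By induction on $E:=|X||Y|$ and Lemma~\ref{lem:union}, the class $\cG$ of proper submatrices of $g$ is weak. (For $E=1$ it is empty, and so vacuously weak.) Let $\cW$ be a family on $m\le d^{O(1)}$ points with $\tau(\cW)\ge d$ and with $k:=\cost_\cG(\cW)$ small.

In the plain model we may also assume that
\begin{equation}\label{eq:sparse}
|W|\le\sqrt d\qquad\text{for all }W\in\cW.
\end{equation}
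Indeed, take the family for $d_0=\lfloor d^{\epsilon}\rfloor$, where the constant $\epsilon>0$ is so small that its ground set has at most $\sqrt d$ points. Let $\cW$ be the union of $\lceil d/d_0\rceil$ copies of it on disjoint ground sets. Then $\tau(\cW)\ge d$, and the cost is at most $\lceil d/d_0\rceil\cdot o(d_0)=o(d)$.

\medskip
\noindent\emph{The families.} Put $D=4d^2$ and $n=mD^E$. For $j\in[E]$, split $[n]$ into consecutive \emph{level-$j$ blocks} of length $mD^j$. Define:
\begin{itemize}
\item $\cZ_0$, the family of sets that omit fewer than $d$ points of $[n]$;
\item $\cZ_j$ for $j\in[E]$, the family of sets whose trace on every level-$j$ block is a member of $\cW$, placed on the first $m$ points of the block.
\end{itemize}
All these families have $\tau\ge d$. By Lemma~\ref{lem:choice}, it remains to show that $\cost_{\{g\}}(\cZ_0,\dots,\cZ_E)$ is small.

Fix a positive input $(x,y)$. We first find a block $P$, of some level $j$, in which every entry of $g$ that occurs as a pair $(x_i,y_i)$ occurs at least $D$ times. Start from $[n]$. If some entry occurs in the current block, but fewer than $D$ times, pass to one of its $D$ sub-blocks in which that entry does not occur. Each step removes an entry, so we stop after at most $E-1$ steps.

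Let $\mu$ be the empirical distribution of the pairs $(x_i,y_i)$ for $i\in P$. Let $X',Y'$ be the supports of its marginals $p,q$, and let $S\times T\subseteq X'\times Y'$ be a heavy rectangle provided by the hypothesis. The data $P,X',Y',S,T$ can be described with $O(\log d)$ bits. There are two cases.

\medskip
\noindent\emph{Case 1: $\mu(S\times T)>0$.} Then $S\times T$ is a $1$-rectangle. For $i\in P$ put
\[
w_i:=\II\{x_i\in S\}+\II\{y_i\in T\}-1.
\]
Heaviness gives $\sum_iw_i\ge0$, and the choice of $P$ gives $\sum_iw_i^2\ge D$. Identify $P$ with a subset of $\mathbb F_2^\ell$, where $2^\ell\le2n$. By orthogonality of characters, some $a\in\mathbb F_2^\ell$ and some sign $\zeta$ satisfy
\[
\zeta\sum_{i\in P}(-1)^{a\cdot i}w_i\ge\sqrt D=2d.
\]
Adding $\sum_iw_i\ge0$, we see that the set $\Lambda=\{i\in P:(-1)^{a\cdot i}=\zeta\}$ has $\sum_{i\in\Lambda}w_i\ge d$.

Consider the rectangle of all $(x',y')$ for which the two counts
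\[
|\{i\in\Lambda:x'_i\in S\}|,\qquad|\{i\in\Lambda:y'_i\in T\}|
\]
are the same as for $(x,y)$. The counts add up to at least $|\Lambda|+d$. So every such input has at least $d$ coordinates in $S\times T$, and the rectangle excludes $\cZ_0$. It is described by $a$, $\zeta$ and the counts, which take $O(\log d)$ further bits.

\medskip
\noindent\emph{Case 2: $\mu(S\times T)=0$.} Take complements within $X'$ and $Y'$. By~\eqref{eq:ie}, also $\mu(\bar S\times\bar T)=0$. Let $g^{(1)}$ and $g^{(0)}$ be the restrictions of $g$ to $S\times\bar T$ and $\bar S\times T$. Both have positive measure, so they are nonempty proper submatrices and belong to $\cG$. Define strings $s(x'),t(y')\in\{0,1\}^P$ by
\[
s(x')_i:=\II\{x'_i\in S\},\qquad t(y')_i:=\II\{y'_i\notin T\}.
\]
Then $s(x)=t(y)$.

We construct a test $U$ containing $(x,y)$ such that
\begin{equation}\label{eq:agree}
s(x')=t(y')\qquad\text{for all }(x',y')\in U\text{ whose zero set is in }\cZ_j.
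\end{equation}
In both models, $U$ requires $x'_i\in X'$ and $y'_i\in Y'$ for all $i\in P$. In the equality model it further requires $s(x')=t(y')$, and~\eqref{eq:agree} is trivial.

In the plain model, $S\times T$ is a $0$-rectangle by~\eqref{eq:star}. Color $\{0,1\}^P$ greedily with at most $(n+1)^{2\sqrt d}$ colors, so that distinct strings at distance at most $2\sqrt d$ get distinct colors. Let $U$ require that $s(x')$ and $t(y')$ both have the same Hamming weight and the same color as $s(x)$. This is a rectangle, described by $O(\sqrt d\log d)$ further bits. Suppose $(x',y')\in U$ has its zero set in $\cZ_j$. Each $i$ with $s(x')_i=1$ and $t(y')_i=0$ lies in the zero set, so by~\eqref{eq:sparse} there are at most $\sqrt d$ of them. As the weights are equal, there are equally many $i$ with $s(x')_i=0$ and $t(y')_i=1$. The two strings are thus within distance $2\sqrt d$ and have the same color. This proves~\eqref{eq:agree}.

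Finally, each $\omega\in\{0,1\}^P$ assigns the gadget $g^{(\omega_i)}$ to the coordinate $i$. On the first $m$ coordinates of $P$, fix tests $R_{\omega,1},\dots,R_{\omega,2^k}$ that cover the positive inputs for these gadgets and exclude $\cW$. Write $R_{\omega,e}$ as $A_{\omega,e}\times B_{\omega,e}$ in the plain model, and as $\{a_{\omega,e}=b_{\omega,e}\}$ in the equality model. Let $U_e$ be the set of $(x',y')\in U$ whose restrictions $x'',y''$ to these $m$ coordinates satisfy
\[
x''\in A_{s(x'),e}\ \text{ and }\ y''\in B_{t(y'),e},\qquad\text{respectively}\qquad a_{s(x'),e}(x'')=b_{t(y'),e}(y'').
\]
Each player uses only his or her own string, so $U_e$ is a test. Since $s(x)=t(y)$, some $U_e$ contains $(x,y)$. If an input in $U_e$ had its zero set in $\cZ_j$, then by~\eqref{eq:agree} its restriction would lie in $R_{s(x'),e}$ and have its zero set in $\cW$. This is impossible, so $U_e$ excludes $\cZ_j$.

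\medskip
In both cases, $(x,y)$ lies in a test that excludes one of $\cZ_0,\dots,\cZ_E$. The test is described by $k+O(\log d)$ bits in the equality model, and by $k+O(\sqrt d\log d)$ bits in the plain model. These bounds are small, so $\{g\}$ is weak by Lemma~\ref{lem:choice}. The functions $f_\cZ$ of the witnessing families prove the proposition.\qed

\end{document}
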